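\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Bs}{B_{\mathrm{s}}}
\newcommand{\Bv}{B_{\mathrm{v}}}
\newcommand{\fD}{\mathscr{D}}
\newcommand{\fS}{\mathscr{S}}
\newcommand{\fV}{\mathscr{V}}
\newcommand{\cO}{\mathcal{O}}
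\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Wave-borne vortex rings]{Existence and nonexistence of capillary-gravity wave-borne vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct three-dimensional solitary water waves of finite energy that carry a submerged vortex ring. The water has finite depth, and gravity and surface tension act on its free surface. Two kinds of ring are treated. A hollow ring has a core of air at constant pressure. A filled ring has a core of swirling water bounded by a vortex sheet, and gives a weak solution of the Euler equations with compactly supported vorticity. Both exist for every positive surface tension and every positive wave speed below the least linear phase speed. As their radius tends to zero, the hollow rings descend to the bed, while the filled rings approach an explicit height in the lower half of the layer.

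We also show that the bed cannot be removed. On infinitely deep water, in the same range of speeds, there is no small-amplitude three-dimensional solitary wave with submerged compactly supported vorticity of any kind. This is false in two dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{vortex ring} is a solid torus about which a fluid circulates, and which travels along its axis by self-induction. Its core may contain the same fluid as its surroundings, as in a smoke ring, or it may be a bubble of air. In an unbounded fluid, thin steady rings with distributed vorticity were constructed by Fraenkel~\cite{Fraenkel}, and hollow rings and rings bounded by vortex sheets by Meyer and Seis~\cite{MeyerSeis}. These solutions are axisymmetric. A ring that moves horizontally beneath the surface of a body of water has no such symmetry. We ask whether it can nevertheless travel steadily, together with the wave that it raises.

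The two-dimensional version of this question is well understood. Shatah, Walsh, and Zeng~\cite{SWZ} found slow solitary capillary-gravity waves on deep water carrying a point vortex or a vortex patch. Varholm~\cite{Varholm} treated point vortices in finite depth, and Du and Zou~\cite{DuZou} have recently returned to waves with compactly supported vorticity. Waves whose speed is not small were obtained by Chen, Varholm, Walsh, and Wheeler~\cite{CVWW} without surface tension, and by Slease, Walsh, and Zhong~\cite{SlWZ} with surface tension on both the air--water interface and a hollow core.

In three dimensions, fully localized irrotational capillary-gravity waves are known to exist in finite and infinite depth~\cite{GrovesSun,BGW18,BGW22}. There are also rotational waves, both doubly periodic~\cite{LSW,SVW} and solitary~\cite{GrovesWahlen}, but their vorticity does not decay at infinity. Chen, Walsh, and Wheeler~\cite{CWW} determined the far-field form that a deep-water solitary wave with localized vorticity must have, and pointed out the absence of any existence theorem in three dimensions. As far as we know, no three-dimensional traveling wave with localized vorticity, whether regular or singular, has been constructed since then in any depth.

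In this paper we construct such waves in finite depth. We also prove that the small-amplitude deep-water waves of~\cite{SWZ} have no three-dimensional counterpart.

\subsection{Wave-borne vortex ring problem}

Write $x=(x',x_3)\in\R^2\times\R$. Consider a wave traveling in the direction $\e_1$ with speed $c>0$ on water of unit density and undisturbed depth $d$. We pass to the moving frame and use $d$ and $c$ as units of length and velocity. The remaining parameters are the Froude number and the Bond numbers,
\[
F^2=\frac{c^2}{gd},\qquad \Bs=\frac{\sigma_{\mathrm s}}{dc^2},\qquad \Bv=\frac{\sigma_{\mathrm v}}{dc^2},
\]
where $g$ is the gravitational acceleration and $\sigma_{\mathrm s},\sigma_{\mathrm v}$ are the coefficients of surface tension on the upper surface and on the core.

Let $\Omega=\{0<x_3<1+\eta(x')\}$ be the region between the bed and the free surface $\fS$. The core is an open solid torus $\fV\subset\subset\Omega$ with boundary $\Sigma$ and outward unit normal $\nu$. In $\fD=\Omega\setminus\overline{\fV}$, the relative velocity $\bu$ satisfies
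\begin{subequations}\label{problem}
\begin{gather}
\dv\bu=0,\quad \curl\bu=0\quad\text{in }\fD,\qquad \bu+\e_1\in L^2(\fD),\label{bulk}\\
\bu\ \text{ is tangent to }\partial\fD,\label{kinematic}\\
\frac12|\bu|^2+\frac{\eta}{F^2}-\Bs\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}=\frac12\quad\text{on }\fS.\label{bernoulli}
\end{gather}
\end{subequations}
We denote by $\gamma$ the circulation of $\bu$ around a meridian of $\Sigma$, oriented so that it passes through the hole of the ring in the direction $\e_1$.

For a \emph{hollow ring}, the pressure in the core is constant. By the laws of Bernoulli and Young--Laplace,
\begin{equation}\label{hollow}
\frac12|\bu|^2+\frac{x_3}{F^2}-\Bv H=q\quad\text{on }\Sigma
\end{equation}
for some constant $q$. Here $H=\dv\nu$ is the sum of the principal curvatures. When $\Bv=\Bs$, this describes a ring of air in water.

For a \emph{filled ring}, the core contains water with relative velocity $\bu_-$, and no surface tension acts on $\Sigma$. We require
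\begin{equation}\label{filled}
\dv\bu_-=0,\quad\curl\bu_-=0\quad\text{in }\fV,\qquad
\bu_-\cdot\nu=0,\quad \frac12|\bu|^2-\frac12|\bu_-|^2=q\quad\text{on }\Sigma.
\end{equation}
The last condition allows the Bernoulli pressures on the two sides to be matched. Thus $\bu$ and $\bu_-$ together form a weak solution of the steady Euler equations in all of $\Omega$. Its vorticity is the compactly supported measure $\nu\times(\bu-\bu_-)\,dS$ on $\Sigma$.

Our only hypothesis is that the wave is slower than every infinitesimal periodic wave:
\begin{equation}\label{subcritical}
\Bs>0,\qquad F^{-2}+\Bs k^2>k\coth k\quad\text{for all }k\geq0.
\end{equation}
For $\Bs\geq1/3$ this just says that $F<1$, but weak surface tension is also allowed.

\subsection{Statement of results}

For $\xi\in\R^2$, set
\begin{equation}\label{symbols}
\mathfrak d(\xi)=\frac1{F^2}+\Bs|\xi|^2-\frac{\xi_1^2}{|\xi|}\coth|\xi|,\qquad
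\mathfrak r(\xi)=\frac{e^{-|\xi|}}{\sinh|\xi|}\,\frac{F^{-2}+\Bs|\xi|^2+\xi_1^2/|\xi|}{\mathfrak d(\xi)}.
\end{equation}
By~\eqref{subcritical}, $\mathfrak d$ is comparable to $1+|\xi|^2$. For a ring at height $b<1$, the surface profile and the vertical force will be described by
\begin{equation}\label{profile}
\widehat{\Upsilon}_b(\xi)=\frac{4\pi^2\xi_1^2\cosh(b|\xi|)}{|\xi|\sinh|\xi|\;\mathfrak d(\xi)},\qquad
\mathfrak f(b)=-\frac{3}{64\pi b^4}+\frac1{8\pi^2}\int_{\R^2}\xi_1^2\sinh(2b|\xi|)\,\mathfrak r(\xi)\,d\xi .
\end{equation}
The function $\mathfrak f$ is strictly increasing on $(0,1)$ and tends to $-\infty$ at $0$. Since $\mathfrak r>e^{-|\xi|}/\sinh|\xi|$ almost everywhere and $\int\xi_1^2e^{-|\xi|}\,d\xi=6\pi$, we have $\mathfrak f(1/2)>0$. Hence $\mathfrak f$ has exactly one zero $b_*$, and $0<b_*<1/2$.

\begin{theorem}[Wave-borne hollow rings]\label{hollow theorem}
Fix an integer $n\geq3$, let $F$ and $\Bs$ satisfy~\eqref{subcritical}, and let $\Bv>0$. For every sufficiently small $\rho>0$ there is a solution of~\eqref{problem} and~\eqref{hollow} with $\eta\in H^{n+2}(\R^2)$, $\Sigma$ of class $C^{n-1}$, and $\bu\in C^{n-2}(\overline{\fD})$. As $\rho\to0$, the following hold.
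\begin{enumerate}[label=\rm(\alph*)]
\item\label{shape} The centerline of the core is a closed curve $b\e_3+\rho X$, where $X$ converges in $C^1$ to the unit circle in the plane $\{x_1=0\}$. In each normal plane of this curve, $\Sigma$ is a polar graph $r=a(1+o(1))$.
\item The core radius, circulation, and height satisfy
\[
a\sim\frac{2\rho^2}{\Bv|\log\rho|^2},\qquad
\gamma\sim\frac{4\pi\rho}{|\log\rho|},\qquad
b^4\sim\frac{3\pi}{32}F^2\Bv^2\,\rho\,|\log\rho|^2 .
\]
\item The surface profile is $\eta=-\rho^3|\log\rho|^{-1}(\Upsilon_0+o(1))$ in $H^{n+2}(\R^2)$.
\end{enumerate}
\end{theorem}

The strategy comes from Slease, Walsh, and Zhong~\cite{SlWZ}, who build on~\cite{CVWW}. They inject a vortex through the bed and shrink its circulation together with its size. The vortex then keeps pace with a wave of fixed speed while barely disturbing the surface, and the singular part of the capillary pressure on the core is absorbed by the Bernoulli constant. We use the same device. In three dimensions, however, a ring feels no Kutta--Joukowski lift in the vertical direction, so its height is decided by much weaker forces. For a hollow ring these are buoyancy and the attraction of its mirror image in the bed. A filled ring is neutrally buoyant, and it sits where the attractions of the bed and of the free surface cancel.

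\begin{theorem}[Wave-borne filled rings]\label{filled theorem}
Fix $n\geq3$ and let $F$ and $\Bs$ satisfy~\eqref{subcritical}. For every sufficiently small $\rho>0$ there is a solution of~\eqref{problem} and~\eqref{filled} with the regularity stated in Theorem~\ref{hollow theorem} and with $\bu_-\in C^{n-2}(\overline{\fV})$. As $\rho\to0$, part~\ref{shape} of that theorem holds, and
\[
a\sim\frac{2\rho^2}{|\log\rho|^2},\qquad
\gamma\sim-\frac{4\pi\rho}{|\log\rho|},\qquad b\to b_*,\qquad
\eta=\frac{\rho^3}{|\log\rho|}\big(\Upsilon_{b_*}+o(1)\big)\quad\text{in }H^{n+2}(\R^2).
\]
\end{theorem}

The core of these rings carries a strong flow along the centerline. The velocities on the two sides of the sheet are then far from parallel, which makes the free boundary problem elliptic without surface tension. The same flow reverses the direction of self-induced motion, as predicted by the formal theory of Moore and Saffman~\cite{MooreSaffman}. This accounts for the sign of $\gamma$, and for the surface being raised above a filled ring and lowered above a hollow one.

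Without a bed, nothing opposes the attraction of the surface. The next theorem turns this into a nonexistence result for arbitrary vortices. We state it in dimensional variables. By a \emph{deep-water wave with submerged vorticity} we mean a steady flow in $\Omega=\{x_3<\eta(x')\}$, with speed $c\in\R$ and relative velocity $\bu=\bv-c\e_1$, such that the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item There is a compact set $K\subset\Omega$, with $\Omega\setminus K$ connected, outside of which $\bv$ is irrotational, square integrable, and $C^1$ up to $\fS$.
\item The profile $\eta\in C^2(\R^2)\cap H^2(\R^2)$ has bounded gradient, the trace of $\bv$ on $\fS$ is in $L^2\cap L^\infty$, and the kinematic and Young--Laplace conditions hold on $\fS$.
\item The set $K$ may contain finitely many hollow cores with $C^2$ boundaries and union $\fV$. In $\Omega\setminus\overline{\fV}$, the velocity and pressure $(\bu,p)\in L^2_{\mathrm{loc}}\times L^1_{\mathrm{loc}}$ solve the steady Euler equations with gravity in the sense of distributions. Near $\partial\fV$ they are $C^1$ up to the boundary and satisfy the kinematic and Young--Laplace conditions.
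\end{enumerate}

\begin{theorem}[Nonexistence in deep water]\label{deep theorem}
Suppose that a deep-water wave with submerged vorticity satisfies
\begin{equation}\label{deep condition}
|c|\Big(|c|+\sup_{\fS}|\bv|\Big)\Big(1+\sup_{\R^2}|\nabla\eta|^2\Big)^{1/4}<2\sqrt{g\sigma_{\mathrm s}}.
\end{equation}
Then $\eta\equiv0$, $\bv\equiv0$ in $\Omega\setminus K$, and there is no hollow core.
\end{theorem}

The right-hand side of~\eqref{deep condition} is the square of the least linear phase speed. So at any slower speed there is no wave with small slope and small surface velocity, however large or strong the vortex may be.

\begin{remark}
The vorticity in Theorems~\ref{hollow theorem} and~\ref{filled theorem} is concentrated on a torus. We do not settle whether there are finite-depth waves whose vorticity is compactly supported and bounded. The solutions are found with Schauder's theorem, and we make no claim about their uniqueness, stability, or continuity in $\rho$.
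\end{remark}

\subsection{Plan of the article}

Section~\ref{ring section} studies a thin ring in a nearly uniform stream. There is no axial symmetry, so neither conformal maps nor a stream function are available. We compare the core with a straight column instead. The linearized dynamic condition is then a Fourier multiplier, familiar from the stability theory of rotating jets~\cite{Ponstein} and plasma pinches~\cite{Tayler}. It degenerates only on long bending waves. As in the construction of constant mean curvature tubes by Mazzeo and Pacard~\cite{MazzeoPacard}, we handle these modes by moving the centerline.

In Section~\ref{surface section} we solve for the free surface and compute the vertical force on the ring. Section~\ref{existence section} combines the two parts in a single fixed point argument. This solves the problem up to one Lagrange multiplier, which vanishes once the height is chosen to balance the vertical force. Section~\ref{deep section}, which is independent of the others, proves Theorem~\ref{deep theorem}.

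\subsection*{Notation}
We write $\T=\R/2\pi\Z$, $\jb t=(1+t^2)^{1/2}$, and $E(x)=1/(4\pi|x|)$. The Fourier transform on $\R^2$ is $\widehat\eta(\xi)=\int e^{-ix'\cdot\xi}\eta\,dx'$, and $|D|$ is the multiplier $|\xi|$. A vector field is called \emph{harmonic} if its divergence and curl vanish. In Sections~\ref{ring section}--\ref{existence section}, $\rho$ is sufficiently small. The symbols $\lesssim$, $O$, and $o$ refer to the limit $\rho\to0$, with $n,F,\Bs,\Bv$ fixed, and are uniform in all other data.

\section{Thin rings in an ambient flow}\label{ring section}

\subsection{Scaling}

We treat both kinds of ring together. Upper signs refer to the hollow case and lower signs to the filled case. Define the small aspect ratio $\ep$ by
\begin{equation}\label{scaling}
\rho=\tfrac12\Bv\,\ep L^2,\qquad L=\log(1/\ep),
\end{equation}
where $\Bv$ is replaced by $1$ in the filled case. Then $L\sim|\log\rho|$. In this section we use \emph{core variables}: the point $x$ represents the physical point $b\e_3+\ep\rho x$, and
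\[
\bu=v_0\bw,\qquad\bu_-=v_0\bw_-,\qquad v_0=\pm\frac{2}{\lambda\ep L}.
\]
The number $\lambda$ is close to $1$ and is chosen in Lemma~\ref{centerline lemma}. Set
\[
(\sigma,W)=(\lambda^2/2,\,0)\ \text{ in the hollow case},\qquad(\sigma,W)=(0,\sqrt{2L})\ \text{ in the filled case},
\]
so that $L-W^2=\pm L$. By~\eqref{scaling}, the dynamic condition on $\Sigma$ says that the function
\begin{equation}\label{G definition}
\mathscr G=\begin{cases}\frac12|\bw|^2-\sigma H+\ep\rho\,(Fv_0)^{-2}x_3&\text{in the hollow case},\\[2pt]
\frac12|\bw|^2-\frac12|\bw_-|^2&\text{in the filled case}\end{cases}
\end{equation}
is constant. All our flows will be reversed by the half-turn $\sS=\operatorname{diag}(-1,-1,1)$, meaning that $\bw(\sS x)=-\sS\bw(x)$.

\subsection{The centerline}

Let $X_0(s)=\cos s\,\e_3-\sin s\,\e_2$. For a curve $X\colon\T\to\R^3$ near $X_0$ in $H^2$, let $T=X'/|X'|$, let $\bn_1$ be the normalized projection of $X_0$ onto $T^\perp$, and let $\bn_2=T\times\bn_1$. We describe centerlines by their failure $f$ to translate under the binormal flow.

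\begin{lemma}[Centerlines]\label{centerline lemma}
For each small $f=(f_1,f_2)\in L^2(\T;\R^2)$ with $f_1$ even and $f_2$ odd, there are $X\in H^2(\T;\R^3)$ and $\lambda,\mu\in\R$, depending smoothly on $f$, such that $|X'|=1$, $X(-s)=\sS X(s)$, and
\begin{equation}\label{centerline equation}
X''+\lambda X'\times\e_1=f_1\bn_1+f_2\bn_2+\mu\big(\e_3-(\e_3\cdot T)T\big).
\end{equation}
Moreover, $\|X-X_0\|_{H^2}+|\lambda-1|+|\mu|\lesssim\|f\|_{L^2}$.
\end{lemma}

\begin{proof}
We solve~\eqref{centerline equation} among curves with the stated symmetry, under the constraints $\int|X'|^2\,ds=2\pi$ and $\int X\cdot\e_3\,ds=0$. This is a smooth equation from $H^2\times\R^2$ to $L^2\times\R^2$ that respects the symmetry. For $f=0$ it is solved by $(X,\lambda,\mu)=(X_0,1,0)$.

The first component of the linearization there is $\dot X_1\mapsto\dot X_1''$, which is invertible on odd functions. The function $\zeta=\dot X_3-i\dot X_2$ has real Fourier coefficients $\zeta_j$, and the other two components are
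\[
\zeta''-i\zeta'+\dot\lambda e^{is}-\tfrac12\dot\mu(1+e^{2is}).
\]
The symbol $j-j^2$ vanishes only for $j=0,1$. These two modes of the equation determine $\dot\mu$ and $\dot\lambda$, and the constraints determine $\zeta_0$ and $\zeta_1$. So the implicit function theorem applies. Finally, \eqref{centerline equation} gives $X''\cdot X'=0$, and hence $|X'|=1$.
\end{proof}

Put $\delta=\ep^{1/25}$, $\T_\ep=\R/(2\pi/\ep)\Z$, and $\bS=\T_\ep\times\T$. Functions on $\bS$ are expanded in the modes $e^{i(kz+j\theta)}$, where $k\in\ep\Z$ and $j\in\Z$. We identify Fourier multipliers with their symbols. Let $\Pi_0$ be the projection onto constants, let $\Pi_1$ be the projection onto the modes with $|j|=1$ and $|k|\leq\delta$, and let $\Pi_2=1-\Pi_0-\Pi_1$. Let $\mathscr X=H^{n+3/2}(\bS)$ in the hollow case and $\mathscr X=H^{n+1/2}(\bS)$ in the filled case. We call $(f,h,\ba)$ \emph{admissible} if
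\begin{enumerate}[label=\rm(\roman*)]
\item $f$ is a trigonometric polynomial of degree at most $\delta/\ep$, with the parity in Lemma~\ref{centerline lemma} and $\|f\|_{L^2}\leq L^{-1/4}$;
\item $h=\Pi_2h$ is real and even, meaning that $h(-z,-\theta)=h(z,\theta)$, and $\|h\|_{\mathscr X}\leq\ep^{2/5}$;
\item $\ba$ is a harmonic vector field on $\{|x|<4\}$, reversed by $\sS$, with $|\ba|\leq1/L$.
\end{enumerate}
The function $h$ will give the cross-sections of the core, and $\ba$ the flow reflected from the bed and the free surface. The admissible triples form a convex set that is compact in $L^2$. Fix one of them for the rest of the section.

In core variables the centerline is $Y(z)=\ep^{-1}X(\ep z)$, $z\in\T_\ep$. From now on we regard $T,\bn_1,\bn_2$ as functions of $z$, and define $\kappa_i=\partial_zT\cdot\bn_i$ and $\tau=\partial_z\bn_1\cdot\bn_2$. By~\eqref{centerline equation},
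\begin{equation}\label{kappa splitting}
\kappa=f^\ep+\kappa^\circ,\qquad f^\ep(z)=\ep f(\ep z),\qquad\kappa_i^\circ=\ep(\mu\e_3-\lambda T\times\e_1)\cdot\bn_i.
\end{equation}

\begin{lemma}\label{curvature lemma}
For each fixed $l\geq0$ we have, in norms on $\T_\ep$,
\[
\|\partial_z^l(\kappa,\tau)\|_{L^2}\lesssim\delta^l\ep^{1/2},\qquad
\|\kappa^\circ\|_{H^l}+\ep^{-1}\|\partial_z\kappa^\circ\|_{H^l}\lesssim\ep^{1/2}.
\]
In particular, $\kappa$, $\tau$, and their derivatives are pointwise $O(\ep^{1/2})$.
\end{lemma}

\begin{proof}
Let $N=\delta/\ep$, so that $\|f\|_{H^l}\lesssim N^l$ and $\|f\|_{L^\infty}\lesssim N^{1/2}$. As functions of $s$, each of $X''$, $\kappa/\ep$, and $\tau/\ep$ has the form $P_0(s,X')+P_1(s,X')f$ with $P_0,P_1$ smooth. By the Moser inequalities, the $H^l(\T)$ norm of such an expression is $O(1)$ for $l=0$, and for $l\geq1$ is at most a constant times
\[
(1+\|f\|_{L^\infty})(1+\|X'\|_{H^l})+\|f\|_{H^l}.
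\]
By induction it is $O(N^l)$. Rescaling gives the first estimate. It follows that every $z$-derivative of positive order of the frame is $O(\ep^{1/2})$ in $L^2$ and $L^\infty$, which gives the second.
\end{proof}

\subsection{Tubular coordinates}

Write $y=r\omega\in\R^2$ with $\omega=(\cos\theta,\sin\theta)$, and set
\[
\e_r=\cos\theta\,\bn_1+\sin\theta\,\bn_2,\qquad\e_\theta=T\times\e_r,\qquad\Psi_0(y,z)=Y(z)+r\e_r.
\]
The Jacobian of $\Psi_0$ is $1-\kappa\cdot y$. With $R=\ep^{-1/4}$, the map $\Psi_0$ is injective on $\{r<2R\}$. Indeed, since $X$ is $C^1$ close to $X_0$,
\begin{equation}\label{chord arc}
|Y(z+t)-Y(z)|\gtrsim|t|\quad\text{for }|t|\leq\pi/\ep.
\end{equation}
Two preimages of a point $x$ therefore have $z$-coordinates within $O(R)$ of each other. Both are critical points of $|x-Y(z)|^2$, which is strictly convex between them because $R|\kappa|\ll1$.

Choose an extension $\tilde h(y,z)$ of $h$ from $\{r=1\}$, linear in $h$ and supported in $\{1/2<r<2\}$, with $\|\tilde h\|_{H^{n+1}}\lesssim\|h\|_{H^{n+1/2}}$. Define
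\[
\Psi(y,z)=\Psi_0\big((1+\tilde h)y,z\big),\qquad\fV=\Psi(\{r<1\}),\qquad\mathscr E=\R^3\setminus\overline{\fV}.
\]
We identify $\Sigma$ with $\bS$ by means of $\Psi$.

The symbol $\cO(\alpha)$ stands for a function on $\bS$ whose $H^{n-1/2}$ norm is $O(\alpha)$, or for a function on a region $\{r_1\leq r<r_2\}$, with $r_1,r_2$ fixed, whose $H^n$ norm is $O(\alpha)$. These spaces are algebras, with constants independent of $\ep$. In particular, a smooth function of $(\tilde h,\nabla\tilde h,\kappa,\tau)$ that vanishes to second order at the origin is $\cO(\ep^{4/5})$.

On $\bS$, with $J=1-(1+h)\kappa\cdot\omega$, we have
\begin{equation}\label{tangent vectors}
\begin{gathered}
\Psi_\theta=(1+h)\e_\theta+h_\theta\e_r,\qquad\Psi_z=JT+h_z\e_r+\tau(1+h)\e_\theta,\\
\mathbf N:=\Psi_\theta\times\Psi_z=J(1+h)\e_r-Jh_\theta\e_\theta+(1+h)(\tau h_\theta-h_z)T.
\end{gathered}
\end{equation}
The inverse of the induced metric therefore satisfies
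\begin{equation}\label{metric}
\mathsf g^{\theta\theta}=1-2h+\cO(\ep^{4/5}),\qquad
\mathsf g^{zz}=1+2\kappa\cdot\omega+\cO(\ep^{4/5}),\qquad
\mathsf g^{z\theta}=\cO(\ep^{1/2}).
\end{equation}
The mean curvature is a smooth function of $\theta$, of $h$ and its first two derivatives, and of $\kappa,\tau$ and their first derivatives. Expanding about the straight cylinder gives, in the hollow case,
\begin{equation}\label{mean curvature}
H=1-h-h_{\theta\theta}-h_{zz}+\cO(\ep^{1/2}).
\end{equation}

Under $\Psi$, Laplace's equation becomes $\dv(\sA\nabla\varphi)=0$, where $\sA=(\det D\Psi)D\Psi^{-1}D\Psi^{-T}$. Here
\begin{equation}\label{A bounds}
\sA-I=\cO(\ep^{2/5})\ \text{ on }\{r<4\},\qquad|\sA-I|\lesssim\ep^{1/4}\ \text{ on }\{r<2R\}.
\end{equation}
Suppose that $\dv(\sA\nabla\varphi+\sG)=0$ in $\{1<r<3\}$ and that the radial component of $\sA\nabla\varphi+\sG$ equals $g$ at $r=1$. Then
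\begin{equation}\label{regularity}
\|\nabla\varphi\|_{H^n(1<r<2)}\lesssim\|\nabla\varphi\|_{L^2(1<r<3)}+\|\sG\|_{H^n(1<r<3)}+\|g\|_{H^{n-1/2}}.
\end{equation}
This follows by applying the local regularity estimate for the Neumann problem on cells of unit length in $z$, to $\varphi$ minus its mean, and summing the squares. Coefficients in $H^n$ suffice because $n\geq3$. The same estimate holds with all three regions replaced by $\{r<1\}$.

\subsection{The flow outside the core}

The Biot--Savart field of the centerline,
\[
\bB(x)=\frac12\int_{\T_\ep}\frac{T(z)\times(x-Y(z))}{|x-Y(z)|^3}\,dz,
\]
is harmonic away from it and has circulation $2\pi$. Let $\cM$ be convolution on $\T_\ep$ with the kernel $(2|t|)^{-1}\mathbf 1_{\{1<|t|<\pi/\ep\}}$. Its symbol $M(k)=\int_1^{\pi/\ep}t^{-1}\cos(kt)\,dt$ equals $-\log(\ep+|k|)+O(1)$ for $|k|\leq1$, and is $O(1)$ otherwise. Consequently,
\begin{equation}\label{M bounds}
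|M|\lesssim L,\qquad|M-L|\lesssim1+|k|/\ep,\qquad \tfrac1{25}L-C\leq M\leq L+C\ \text{ for }|k|\leq\delta.
\end{equation}
Define
\[
V(z)=\tfrac12T\times\big((\cM\kappa_1)\bn_1+(\cM\kappa_2)\bn_2\big)-v_0^{-1}\e_1.
\]
By Lemma~\ref{curvature lemma} and $L\delta\ll1$, for each fixed $l$,
\begin{equation}\label{V bounds}
\|V\|_{H^l}\lesssim L\ep^{1/2},\qquad\|\partial_zV\|_{H^l}\lesssim\ep^{1/2}.
\end{equation}
The next lemma is a form of the local induction approximation.

\begin{lemma}[Incident flow]\label{incident lemma}
The field $\bw_0(x)=\bB(x)+v_0^{-1}(\ba(\ep x)-\e_1)$ satisfies
\[
\bw_0\circ\Psi_0=r^{-1}\e_\theta+V+\cO(\ep^{1/2})\quad\text{on }\{1/2<r<3\}.
\]
\end{lemma}

\begin{proof}
The term containing $\ba$ is pointwise $O(\ep)$ together with its derivatives, so it is $\cO(\ep^{1/2})$. We first estimate the rest of the error in $L^2(1/4<r<4)$.

Let $x=Y(z)+r\e_r$ and $|t|\leq\pi/\ep$. Put
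\[
\alpha(t)=T(z+t)-T(z),\qquad\bar\alpha(t)=\int_0^t\alpha,\qquad\varsigma=(\ep\jb t)^{1/2}\lesssim1,
\]
so that $x-Y(z+t)=r\e_r-tT-\bar\alpha$. Let $\kappa^*(z)$ be the Hardy--Littlewood maximal function of $|\kappa|$. Then $\|\kappa^*\|_{L^2}\lesssim\ep^{1/2}$, so errors that are pointwise $O(\kappa^*)$ are acceptable. We have
\[
|\alpha|+|\bar\alpha/t|\lesssim\min(\kappa^*|t|,\varsigma),\qquad T\cdot\alpha=-\tfrac12|\alpha|^2.
\]
Let $d=|x-Y(z+t)|$ and $d_0=(r^2+t^2)^{1/2}$. Both are comparable to $\jb t$, by~\eqref{chord arc} for large $|t|$ and by the smallness of $\bar\alpha$ for bounded $|t|$. Moreover $|d^2-d_0^2|\lesssim\kappa^*t^2(1+|t|\varsigma)$.

The numerator in the integral defining $\bB$ is
\[
r\e_\theta+T\times(t\alpha-\bar\alpha)+r\alpha\times\e_r-\alpha\times\bar\alpha=O(1+|t|\varsigma).
\]
Replacing $d$ by $d_0$ thus changes the integrand by $O(\kappa^*(\jb t^{-3}+\ep))$. After this replacement, the last two terms of the numerator contribute $O(\kappa^*(\jb t^{-2}+\varsigma\jb t^{-1}))$. All these errors integrate to $O(\kappa^*)$. The first term of the numerator contributes $r^{-1}\e_\theta+O(\ep^2)$ to $\bB$.

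For the second term, we use $t\alpha-\bar\alpha=\int_0^tt'Y''(z+t')\,dt'$ and Fubini's theorem:
\[
\int\frac{t\alpha-\bar\alpha}{d_0^3}\,dt=\int K(t)Y''(z+t)\,dt,\qquad
K(t)=|t|\int_{|t|}^{\pi/\ep}\frac{dt'}{(r^2+t'^2)^{3/2}}=\frac{\mathbf 1_{\{|t|>1\}}}{2|t|}+O(\jb t^{-3}+\ep).
\]
Also $Y''(z+t)=\sum_i\kappa_i(z+t)\bn_i(z)+O(\varsigma|\kappa(z+t)|)$. Hence this integral equals $\sum_i(\cM\kappa_i)\bn_i$, up to an error bounded by the convolution of $|\kappa|$ with a kernel of mass $O(1)$. Young's inequality completes the $L^2$ estimate.

In the coordinates $\Psi_0$, with $J_0=1-\kappa\cdot y$, the Laplacian is
\[
\Delta_y-J_0^{-1}\kappa\cdot\nabla_y+\big(J_0^{-1}(\partial_z-\tau\partial_\theta)\big)^2.
\]
It annihilates the Cartesian components of $\bB$. By Lemma~\ref{curvature lemma} and~\eqref{V bounds}, it maps those of $r^{-1}\e_\theta+V$ to $\cO(\ep^{1/2})$. Interior elliptic estimates on unit cells now upgrade the $L^2$ bound to $H^n$.
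\end{proof}

For $j\neq0$, the exterior Dirichlet--Neumann operator of the straight cylinder has symbol
\begin{equation}\label{Lambda plus}
\Lambda_+=|j|+|k|\frac{K_{|j|-1}(|k|)}{K_{|j|}(|k|)},\qquad|j|\leq\Lambda_+\leq|j|+|k|,
\end{equation}
where $K_j$ is the modified Bessel function. We read $j^2/\Lambda_+$ as $0$ when $j=0$. Let $\dot H^1(\mathscr E)$ consist of the functions in $L^6(\mathscr E)$ with gradient in $L^2(\mathscr E)$.

\begin{lemma}[Exterior Neumann problem]\label{Neumann lemma}
For $g\in H^{n-1/2}(\bS)$ there is a unique harmonic function $\phi\in\dot H^1(\mathscr E)$ with $\nabla\phi\cdot\mathbf N=g$ on $\Sigma$. Writing $\|\cdot\|$ for the norm of $H^{n-1/2}(\bS)$, we have
\[
\|\nabla\phi\|_{L^2(\mathscr E)}+\|\nabla(\phi\circ\Psi)\|_{H^n(1<r<2)}\lesssim L^{1/2}\|g\|.
\]
If $g$ has no modes with $j=0$, then also $\|\nabla_{z,\theta}(\phi|_\Sigma+\Lambda_+^{-1}g)\|\lesssim\ep^{1/4}\|g\|$.
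\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{trace}
\|\varphi\|_{L^2(\Sigma)}^2\lesssim L\|\nabla\varphi\|_{L^2(\mathscr E)}^2\quad\text{for }\varphi\in\dot H^1(\mathscr E).
\end{equation}
Fix an extension operator from the annulus $1<r<2$ to the disk that is bounded on $L^2$ and $H^1$ and preserves constants, and apply it in each cross-section. By Poincar\'e's inequality, this extends $\varphi$ to $\R^3$ with a comparable Dirichlet integral. Let $\mathcal T=\Psi(\{r<2\})$. By Schur's test and~\eqref{chord arc}, the norm of $\mathbf 1_{\mathcal T}(-\Delta)^{-1}\mathbf 1_{\mathcal T}$ on $L^2$ is at most
\[
\sup_{x\in\mathcal T}\int_{\mathcal T}E(x-\tilde x)\,d\tilde x\lesssim L.
\]
Thus $\|\varphi\|^2_{L^2(\mathcal T)}\lesssim L\|\nabla\varphi\|^2_{L^2}$, and the trace theorem gives~\eqref{trace}. Existence, uniqueness, and the first estimate follow from the Lax--Milgram theorem and~\eqref{regularity}.

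Now suppose that $g$ has no modes with $j=0$. Let $\phi_0$ be the decaying solution of the flat problem $\Delta\phi_0=0$ in $\{r>1\}$, $\partial_r\phi_0=g$ on $\bS$. Its trace is $-\Lambda_+^{-1}g$. Since $\Lambda_+\geq1$ and $t^{|j|}K_{|j|}(t)$ is decreasing,
\[
\|\nabla\phi_0\|_{L^2}\lesssim\|g\|,\qquad\|\phi_0(r,\cdot)\|_{L^2(\bS)}\lesssim r^{-1}\|g\|.
\]
Let $\phi_1=\chi(r/R)\phi_0$, where $\chi$ is smooth, equals $1$ on $[0,1]$, and is supported in $[0,2)$. Then $\Delta\phi_1$ is supported in $\{R\leq r\leq2R\}$ and has mean zero in $\theta$. By Caccioppoli's inequality, $\|\Delta\phi_1\|_{L^2}\lesssim R^{-2}\|g\|$.

Transplant $\phi_1$ to $\mathscr E$ using $\Psi$. For $\varphi\in\dot H^1(\mathscr E)$,
\[
\int_{\mathscr E}\nabla(\phi-\phi_1)\cdot\nabla\varphi\,dx=\int_{1<r<2R}\big(\varphi\,\Delta\phi_1-(\sA-I)\nabla\phi_1\cdot\nabla\varphi\big)\,dy\,dz.
\]
By Poincar\'e's inequality on circles and~\eqref{A bounds}, the right-hand side is $O(\ep^{1/4}\|g\|\,\|\nabla\varphi\|_{L^2})$. Hence $\|\nabla(\phi-\phi_1)\|_{L^2}\lesssim\ep^{1/4}\|g\|$. To conclude, apply~\eqref{regularity} to $\phi-\phi_0$, with zero boundary datum and $\sG=(\sA-I)\nabla\phi_0=\cO(\ep^{2/5}\|g\|)$, and take traces.
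\end{proof}

From now on, $\phi$ denotes the solution with datum $g=-\bw_0\cdot\mathbf N$, and
\[
\bw=\bw_0+\nabla\phi.
\]
This field is harmonic in $\mathscr E\cap\{|x|<4/\ep\}$, is tangent to $\Sigma$, and has circulation $2\pi$.

\begin{lemma}\label{outer lemma}
On $\Sigma$ we have $\frac12|\bw|^2=\frac12+(j^2/\Lambda_+-1)h+2V\cdot\e_\theta+\cO(\sqrt{L\ep})$. Moreover $\|\nabla\phi\|_{L^2(\mathscr E)}\lesssim1$.
\end{lemma}

\begin{proof}
Composition with $\Psi_0^{-1}\circ\Psi$ is bounded on $H^n$. So Lemma~\ref{incident lemma} gives $\bw_0=(1+h)^{-1}\e_\theta+V+\cO(\ep^{1/2})$ on $\Sigma$, and by~\eqref{tangent vectors},
\[
g=h_\theta-V\cdot\e_r+\cO(\ep^{1/2})=\cO(\ep^{2/5}).
\]
This proves the bound on $\nabla\phi$. We apply the second part of Lemma~\ref{Neumann lemma} to $h_\theta-V\cdot\e_r$ and the first part to the remainder, obtaining
\[
\phi_\theta=(j^2/\Lambda_+)h+\Lambda_+^{-1}(V\cdot\e_\theta)+\cO(\sqrt{L\ep}).
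\]
The function $V\cdot\e_\theta$ has only modes with $|j|=1$, and on these $|1-\Lambda_+^{-1}|\leq|k|$. By~\eqref{V bounds} we may therefore drop the factor $\Lambda_+^{-1}$ in front of it. Consequently,
\[
\bw\cdot\Psi_\theta=1+(j^2/\Lambda_+)h+2V\cdot\e_\theta+\cO(\sqrt{L\ep}),\qquad\bw\cdot\Psi_z=\cO(L^{1/2}\ep^{2/5}).
\]
Since $\bw$ is tangent to $\Sigma$, its length is determined by these two components and~\eqref{metric}.
\end{proof}

\subsection{The flow inside the core}

In the filled case we take $\bw_-=W\nabla_x(z+\phi_-)$. Here $\phi_-$ is the single-valued function on $\fV$, unique up to a constant, that makes $\bw_-$ divergence free and tangent to $\Sigma$. The interior Dirichlet--Neumann operator of the straight cylinder has symbol
\begin{equation}\label{Lambda minus}
\Lambda_-=|j|+|k|\frac{I_{|j|+1}(|k|)}{I_{|j|}(|k|)}\leq|j|+|k|,\qquad\text{with }\ \Lambda_-\leq k^2/2\ \text{ if }j=0.
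\end{equation}
We read $k^2/\Lambda_-$ as $0$ when $k=0$.

\begin{lemma}\label{inner lemma}
On $\Sigma$ we have $\frac12|\bw_-|^2=W^2\big(\frac12+\kappa\cdot\omega-(k^2/\Lambda_-)h\big)+\cO(\ep^{1/2})$.
\end{lemma}

\begin{proof}
We work on $\{r<1\}$ and list cylindrical components in the order $(r,\theta,z)$. The condition on $\phi_-$ is that $\sA\nabla(z+\phi_-)$ be divergence free and tangent to the boundary. With $P=\frac12r^2(1+\tilde h)^2$, direct computation gives
\[
\sA\nabla z=\frac{(\tau P_\theta-P_z,\,-\tau rP_r,\,P_r)}{r\big(1-(1+\tilde h)\kappa\cdot y\big)}
=\nabla z+Z_h+(0,-\tau r,\kappa\cdot y)+\cO(\ep^{4/5}),
\]
where $Z_h=(-r\tilde h_z,\,0,\,r^{-1}(r^2\tilde h)_r)$ is divergence free.

Let $\phi_0$ solve the flat problem $\Delta\phi_0=0$ in $\{r<1\}$, $\partial_r\phi_0=h_z$ on $\bS$. Then $\partial_z\phi_0=-(k^2/\Lambda_-)h$ on $\bS$. The field $Z_h+\nabla\phi_0$ is divergence free and tangent, so the energy estimate and~\eqref{regularity} give $\nabla\phi_0=\cO(\ep^{2/5})$. Next, $\phi_1=\frac18(3-r^2)\,\partial_z\kappa\cdot y$ satisfies $\Delta_y\phi_1=-\partial_z\kappa\cdot y$, and $\partial_r\phi_1=0$ on $\bS$. It follows that
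\[
Z=\nabla z+Z_h+\nabla\phi_0+(0,-\tau r,\kappa\cdot y)+\nabla_y\phi_1
\]
is divergence free and tangent. By Lemma~\ref{curvature lemma}, $\sG=\sA\nabla(z+\phi_0)-Z=\cO(\delta\ep^{1/2})$.

Now $\sA\nabla(\phi_--\phi_0)+\sG$ is divergence free and tangent. The energy estimate and~\eqref{regularity} give $\nabla(\phi_--\phi_0)=\cO(\delta\ep^{1/2})$. Therefore
\[
W^{-1}\bw_-\cdot\Psi_z=1-(k^2/\Lambda_-)h+\cO(\delta\ep^{1/2}),\qquad W^{-1}\bw_-\cdot\Psi_\theta=\cO(\ep^{2/5}).
\]
The lemma follows from~\eqref{metric} and $W^2\delta\ll1$.
\end{proof}

\subsection{The dynamic condition on the core}

Let $\cL$ be the multiplier with symbol
\[
\ell(j,k)=-1+\frac{j^2}{\Lambda_+}+\frac{W^2k^2}{\Lambda_-}-\sigma(j^2+k^2-1).
\]

\begin{proposition}[Expansion of the dynamic condition]\label{expansion}
For admissible $(f,h,\ba)$, the function~\eqref{G definition} has the form
\begin{equation}\label{G expansion}
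\mathscr G=\tfrac12(1-W^2)-\sigma+\cL h+(\cM-W^2)f^\ep\cdot\omega\pm L\ep\mu\,\e_3\cdot\e_r+\mathscr R,
\end{equation}
where $\mathscr R=\cO(\sqrt{L\ep})$ is even. For fixed $\ep$, both $\mathscr R\in L^2(\bS)$ and $\bB+\nabla\phi\in C^0_{\mathrm{loc}}(\{|x|\geq2/\ep\})$ depend continuously on $(f,h,\ba)$ in the $L^2$ topology.
\end{proposition}

\begin{proof}
Since $2v_0^{-1}=(L-W^2)\lambda\ep$, the definition of $V$ gives
\[
2V\cdot\e_\theta=\cM\kappa\cdot\omega+(L-W^2)\lambda\ep\,(T\times\e_1)\cdot\e_r.
\]
Using~\eqref{kappa splitting}, we deduce
\[
2V\cdot\e_\theta-W^2\kappa\cdot\omega=(\cM-W^2)f^\ep\cdot\omega\pm L\ep\mu\,\e_3\cdot\e_r+(\cM-L)\kappa^\circ\cdot\omega.
\]
The last term is $\cO(\ep^{1/2})$ by~\eqref{M bounds} and Lemma~\ref{curvature lemma}. The gravitational term in~\eqref{G definition} is $\cO(\rho L^2\ep^{3/2})$. Combining these facts with~\eqref{mean curvature} and Lemmas~\ref{outer lemma} and~\ref{inner lemma} proves~\eqref{G expansion}.

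On $\bS$, the half-turn $\sS$ acts by $(z,\theta)\mapsto(-z,-\theta)$. It reverses $\bw_0$, and by uniqueness it reverses $\bw$ and $\bw_-$. Hence $\mathscr G$ is even, as are the explicit terms in~\eqref{G expansion}.

Finally, fix $\ep$ and take a sequence of admissible triples converging in $L^2$. By the uniform bounds, $X$ converges in $C^\infty$, $\tilde h$ in $C^2$, and $\ba$ in $C^\infty_{\mathrm{loc}}$. The cores are thus images of the limiting core under diffeomorphisms of $\R^3$ that converge to the identity in $C^1$ and equal it away from the core. After pulling back, the coefficients and data of the Neumann problems converge uniformly, so their solutions converge in the energy norm. Interpolation with the uniform $H^n$ bounds gives convergence of the traces of $\bw$ and $\bw_-$. Interior estimates give convergence away from the core.
\end{proof}

\begin{lemma}[The linear terms]\label{symbol lemma}
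We have $\|\cL^{-1}\Pi_2\varphi\|_{\mathscr X}\lesssim\delta^{-2}\|\varphi\|_{H^{n-1/2}}$. Moreover, $|M(k)-W^2|\gtrsim L$ for $|k|\leq\delta$.
\end{lemma}

\begin{proof}
The second statement follows from~\eqref{M bounds}. For the first, consider a mode in the range of $\Pi_2$.

In the hollow case, $\sigma=\frac12+o(1)$. If $j=0$, then $-\ell=1-\sigma+\sigma k^2$. If $j\neq0$, then by~\eqref{Lambda plus},
\[
-\ell\geq(|j|-1)\big(\sigma(|j|+1)-1\big)+\sigma k^2.
\]
Since $|k|>\delta$ when $|j|=1$, we obtain $-\ell\gtrsim\delta^2(1+j^2+k^2)$.

In the filled case, we show that $\ell\gtrsim\delta^2(1+|j|+|k|)$. If $j=0$, then $k\neq0$ and $\ell\geq W^2\max(2,|k|)-1$ by~\eqref{Lambda minus}. If $|j|\geq2$, then by the Cauchy--Schwarz inequality,
\[
\ell\geq\frac{j^2+W^2k^2}{|j|+|k|}-1\geq\frac{|j|+|k|}{1+W^{-2}}-1\geq\frac{|j|+|k|}{4}.
\]
If $|j|=1$ and $|k|\geq1$, then $\ell\geq L|k|-1$. If $|j|=1$ and $\delta<|k|<1$, then the expansions of $K_0$ and $K_1$ at the origin give
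\[
1-\Lambda_+^{-1}\leq|k|K_0(|k|)/K_1(|k|)\leq k^2\big(\log(1/|k|)+C\big)\leq k^2(L/25+C).
\]
On the other hand $W^2k^2/\Lambda_-\geq Lk^2$, so $\ell\geq k^2$.
\end{proof}

\section{The free surface and the vertical force}\label{surface section}

We return to physical variables. Throughout this section $(f,h,\ba)$ is admissible, the height satisfies $b\in[\rho^{1/4},1/2]$, and $\bb=b\e_3$.

\subsection{The far field of the ring}

Let $\bu^{\mathrm v}$ be the field $v_0(\bB+\nabla\phi)$, written in physical variables. It is harmonic in $\R^3\setminus\overline{\fV}$. Seen from afar, it is a horizontal dipole of strength
\begin{equation}\label{m definition}
m=\pm4\pi^2\rho^3/L.
\end{equation}

\begin{lemma}\label{dipole lemma}
For $|x-\bb|\geq2\rho$ we have $\bu^{\mathrm v}=\nabla\psi$, where $\psi$ is harmonic and $O(|m||x-\bb|^{-2})$. Moreover,
\[
\psi(x)=m\,\partial_1E(x-\bb)+o(|m|)\,|x-\bb|^{-2}\quad\text{for }|x-\bb|\geq\rho^{1/2}.
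\]
\end{lemma}

\begin{proof}
The exterior of a ball is simply connected, so there is a potential $\psi$ vanishing at infinity. The flux of $\bu^{\mathrm v}$ through $\Sigma$ is zero, because $\bw$ is tangent to $\Sigma$ and $\ba-\e_1$ is divergence free across the core.

Put $\tilde x=(x-\bb)/\rho$. In core variables, the sphere $|\tilde x|=2$ lies at a distance of order $1/\ep$ from $\Sigma$. The mean value property and Lemma~\ref{outer lemma} give $|\nabla\phi|\lesssim\ep^{3/2}$ there. Since $X\to X_0$ in $C^1$, the field $\bu^{\mathrm v}/(\ep v_0)$ differs on this sphere by $o(1)$ from the Biot--Savart field of $X_0$ with circulation $2\pi$. The potential of the latter is $2\pi^2\partial_1E(\tilde x)+O(|\tilde x|^{-3})$.

A decaying harmonic function on $\{|\tilde x|\geq2\}$ with zero flux has mean zero on spheres. By a Kelvin transform, it is bounded by $C|\tilde x|^{-2}$ times the maximum of its gradient on $\{|\tilde x|=2\}$. We apply this to the difference of the two potentials, and note that $2\pi^2\rho^3\ep v_0=m/\lambda$ with $\lambda=1+o(1)$.
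\end{proof}

Let $\psi^*(x',x_3)=\psi(x',-x_3)$ and $\Theta=\psi+\psi^*$. Then $\partial_3\Theta=0$ on the bed. Above the plane $x_3=3/4$, the function $\Theta$ is the Poisson extension of its trace:
\begin{equation}\label{Poisson}
\Theta=e^{-(x_3-3/4)|D|}\vartheta,\qquad\vartheta\in L^2(\R^2).
\end{equation}
By Lemma~\ref{dipole lemma}, $\|\vartheta-\vartheta_0\|_{L^2}=o(|m|)$, where $\vartheta_0$ is the trace of $\Theta_0=m\partial_1E(\cdot-\bb)+m\partial_1E(\cdot+\bb)$. Explicitly,
\begin{equation}\label{dipole transform}
\widehat\Theta_0(\xi,x_3)=m\,\frac{i\xi_1}{|\xi|}\cosh(b|\xi|)\,e^{-|\xi|x_3}\quad\text{for }x_3>b.
\end{equation}

\subsection{The response of the free surface}

\begin{lemma}[Free surface]\label{surface lemma}
Let $\vartheta\in L^2(\R^2)$ be small, and define $\Theta$ by~\eqref{Poisson}. There are $\eta\in H^{n+2}(\R^2)$ and a harmonic function $\Phi$ on $\Omega$, with $\partial_3\Phi=0$ on the bed, such that $-\e_1+\nabla\Theta+\nabla\Phi$ is tangent to $\fS$ and satisfies~\eqref{bernoulli}. After the change of variable $x_3=(1+\eta)t$, the pair $(\eta,\nabla\Phi)\in H^{n+2}(\R^2)\times H^{n+1}(\R^2\times(0,1))$ depends smoothly on $\vartheta$ and vanishes at $\vartheta=0$. If $\widehat\Theta=\alpha(\xi)e^{-|\xi|x_3}$, then its linear part is given by
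\begin{equation}\label{linear response}
\widehat\eta_{\mathrm{lin}}=\frac{i\xi_1\,\alpha}{\mathfrak d\sinh|\xi|},\qquad\widehat\Phi_{\mathrm{lin}}=\alpha\,\mathfrak r\cosh(|\xi|x_3).
\end{equation}
If $\vartheta$ is odd, then $\eta$ is even and $\nabla\Phi$ is reversed by $\sS$.
\end{lemma}

\begin{proof}
Since $\Theta$ is harmonic and $\partial_3\Theta=-|D|\Theta$, the kinematic condition can be written as $\nabla\Phi\cdot(-\nabla\eta,1)=\dv Q$, where
\[
Q=-(\eta,0)-\nabla_{x'}|D|^{-1}\Theta(\cdot,1)+\int_1^{1+\eta}\nabla_{x'}\Theta\,dx_3.
\]
Near $x_3=1$, every Sobolev norm of $\Theta$ is controlled by $\|\vartheta\|_{L^2}$. So $Q\in H^{n+2}$ depends smoothly on small $(\eta,\vartheta)\in H^{n+2}\times L^2$.

In the variables $(x',t)$, the Neumann problem for $\Phi$ says that $\sA_\eta\nabla\Phi+\sG$ is divergence free and tangent to the boundary of the slab. Here $\sG=(Q,-t\dv Q)\in H^{n+1}$, and $\sA_\eta-I\in H^{n+1}$ is a smooth function of $\eta$ that vanishes at $0$. Let $\mathbb P$ be the orthogonal projection of $L^2$ onto gradients. It is bounded on $H^{n+1}$, by elliptic regularity for the flat Neumann problem. We can therefore solve
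\[
\nabla\Phi=-\mathbb P\big((\sA_\eta-I)\nabla\Phi+\sG\big)
\]
by a Neumann series, and the solution is smooth in $(\eta,\vartheta)$.

Condition~\eqref{bernoulli} is now a smooth equation from $H^{n+2}\times L^2$ to $H^n$, satisfied at the origin. Its derivative in $\eta$ there is the multiplier $\mathfrak d$, which is an isomorphism by~\eqref{subcritical}. The implicit function theorem gives the solution, and its uniqueness gives the symmetry. The linearized conditions at $x_3=1$ are
\[
\partial_1\eta+\partial_3(\Theta+\Phi)=0,\qquad(F^{-2}-\Bs\Delta)\eta=\partial_1(\Theta+\Phi),
\]
and substitution shows that~\eqref{linear response} solves them.
\end{proof}

We apply this lemma to the trace in~\eqref{Poisson}, which is odd, and set
\begin{equation}\label{total field}
\Xi=\psi^*+\Phi,\qquad\bu=-\e_1+\bu^{\mathrm v}+\nabla\Xi.
\end{equation}
The function $\Xi$ is harmonic in all of $\Omega$. The field $\bu$ satisfies~\eqref{problem}, except that it need not be tangent to $\Sigma$. From~\eqref{m definition}, \eqref{dipole transform}, and~\eqref{linear response} we find
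\begin{equation}\label{eta asymptotics}
\eta=\mp\rho^3L^{-1}\big(\Upsilon_b+o(1)\big)\quad\text{in }H^{n+2}(\R^2).
\end{equation}

\subsection{The vertical force}

Let $\mathcal B$ be the ball of radius $b/4$ about $\bb$. It contains the core and lies in $\{0<x_3<3/4\}$. Define
\begin{equation}\label{force definition}
\mathscr F=\int_{\partial\mathcal B}\Big(\tfrac12|\bu|^2\nu_3-u_3\,\bu\cdot\nu\Big)\,dS+\mathscr F_0,
\end{equation}
where the buoyancy $\mathscr F_0$ is $|\fV|/F^2$ in the hollow case and $0$ in the filled case. Since $|\fV|\sim2\pi^2\rho^3\ep^2$, equations~\eqref{scaling} and~\eqref{m definition} give, in the hollow case,
\begin{equation}\label{buoyancy}
\frac{\mathscr F_0}{m^2}\sim\frac{3}{64\pi\beta^4},\qquad\beta^4:=\frac{3\pi}{32}F^2\Bv^2\rho L^2.
\end{equation}

\begin{lemma}[Vertical force]\label{force lemma}
We have $|\nabla\Xi|\lesssim|m|b^{-3}$ on $\overline{\mathcal B}$, and
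\[
\mathscr F=m^2\big(\mathfrak f(b)+o(1)\,b^{-4}\big)+\mathscr F_0.
\]
In particular, $\mathscr F<0$ when $b=\rho^{1/4}$, and $\mathscr F>0$ when $b=1/2$.
\end{lemma}

\begin{proof}
The bound on $\nabla\Xi$ follows from Lemmas~\ref{dipole lemma} and~\ref{surface lemma}. By the same lemmas, interior estimates, and~\eqref{dipole transform},
\[
\partial_1\partial_3\psi^*(\bb)=\frac{3m}{64\pi b^4}\big(1+o(1)\big),\qquad
\partial_1\partial_3\Phi(\bb)=-\frac{m}{8\pi^2}\int_{\R^2}\xi_1^2\sinh(2b|\xi|)\,\mathfrak r\,d\xi+o(|m|).
\]
Hence $\partial_1\partial_3\Xi(\bb)=-m(\mathfrak f(b)+o(1)b^{-4})$.

For any harmonic field $\bu$, the field $\frac12|\bu|^2\e_3-u_3\bu$ is divergence free. Expand the integrand in~\eqref{force definition} using~\eqref{total field}. The terms that do not involve $\nabla\psi$ integrate to zero, by the divergence theorem in $\mathcal B$. So do the terms quadratic in $\nabla\psi$ and the cross terms between $\nabla\psi$ and $\e_1$, as one sees by expanding the sphere to infinity. What remains is
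\[
\mathcal I(\psi)=\int_{\partial\mathcal B}\big(\nabla\psi\cdot\nabla\Xi\,\nu_3-\partial_3\psi\,\partial_\nu\Xi-\partial_3\Xi\,\partial_\nu\psi\big)\,dS.
\]
By Lemma~\ref{dipole lemma}, replacing $\psi$ with $m\partial_1E(\cdot-\bb)$ changes this by $o(m^2)b^{-4}$. For $x_0\in\mathcal B$, shrinking the sphere to $x_0$ shows that $\mathcal I(E(\cdot-x_0))=\partial_3\Xi(x_0)$. Differentiating in $x_0$ gives
\[
\mathcal I\big(m\partial_1E(\cdot-\bb)\big)=-m\,\partial_1\partial_3\Xi(\bb),
\]
which is the classical force on a dipole~\cite{Taylor}. This proves the formula for $\mathscr F$.

At $b=1/2$ we have $\mathfrak f>0$ and $\mathscr F_0\geq0$. At $b=\rho^{1/4}$ we have $\mathfrak f\sim-3/(64\pi\rho)$, while $\mathscr F_0/m^2=o(1/\rho)$ by~\eqref{buoyancy}.
\end{proof}

\section{Existence of wave-borne vortex rings}\label{existence section}

\begin{proof}[Proof of Theorems~\ref{hollow theorem} and~\ref{filled theorem}]
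Let $\mathscr K$ be the set of $(f,h,\ba,b)$ with $(f,h,\ba)$ admissible and $b\in[\rho^{1/4},1/2]$. It is convex, and it is compact when the first three components carry the $L^2$ norm. Define a map $(f,h,\ba,b)\mapsto(f_\sharp,h_\sharp,\ba_\sharp,b_\sharp)$ by
\[
(\cM-W^2)f_\sharp^\ep\cdot\omega=-\Pi_1\mathscr R,\qquad
h_\sharp=-\cL^{-1}\Pi_2\mathscr R,\qquad
\ba_\sharp(x)=\nabla\Xi(\bb+\rho x),
\]
and by letting $b_\sharp$ be the point of $[\rho^{1/4},1/2]$ nearest to $b-\mathscr F$.

We check that this map preserves $\mathscr K$. The symmetries hold because $\mathscr R$ is even and $\nabla\Xi$ is reversed by $\sS$. Since $\|f_\sharp^\ep\cdot\omega\|_{L^2(\bS)}=\sqrt{\pi\ep}\,\|f_\sharp\|_{L^2(\T)}$, Proposition~\ref{expansion} and Lemmas~\ref{symbol lemma} and~\ref{force lemma} give
\[
\|f_\sharp\|_{L^2}\lesssim L^{-1/2},\qquad
\|h_\sharp\|_{\mathscr X}\lesssim L^{1/2}\ep^{21/50},\qquad
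|\ba_\sharp|\lesssim\rho^{9/4}.
\]
For small $\rho$ these are less than $L^{-1/4}$, $\ep^{2/5}$, and $1/L$, respectively.

The map is also continuous. Indeed, $\cL$ depends continuously on $\lambda$, and Proposition~\ref{expansion} gives the continuity of $\mathscr R$ and of $\psi$. With the decay in Lemma~\ref{dipole lemma}, it follows that $\vartheta$ is continuous in $L^2$. Lemma~\ref{surface lemma} then gives the continuity of $\ba_\sharp$ and $\mathscr F$. By Schauder's theorem there is a fixed point.

At the fixed point, $\ba=\ba_\sharp$ means that the field~\eqref{total field} coincides with $v_0\bw$ near the core. It is therefore tangent to $\Sigma$, and~\eqref{problem} holds. By Lemma~\ref{force lemma}, $b=b_\sharp$ cannot be an endpoint of its interval, so $\mathscr F=0$. Finally, \eqref{G expansion} reduces to
\begin{equation}\label{multiplier}
\mathscr G=\text{const}\pm L\ep\mu\,\e_3\cdot\e_r\quad\text{on }\Sigma.
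\end{equation}

It remains to show that $\mu=0$. On any closed surface, $\int\nu\,dS=\int H\nu\,dS=0$. In the filled case we also have $\int_\Sigma|\bu_-|^2\nu_3\,dS=0$, because $\frac12|\bu_-|^2\e_3-(\bu_-\cdot\e_3)\bu_-$ is divergence free in $\fV$ and $\bu_-$ is tangent to $\Sigma$. For the same reason, the integral in~\eqref{force definition} equals $\int_\Sigma\frac12|\bu|^2\nu_3\,dS$. Since $\int_\Sigma x_3\nu_3\,dS=|\fV|$, we obtain in both cases
\[
v_0^2\int_\Sigma\mathscr G\,\nu_3\,dS=\mathscr F=0.
\]
On the other hand, \eqref{tangent vectors} shows that $\e_3\cdot\e_r$ and $\e_3\cdot\mathbf N$ both equal $\cos(\ep z)\cos\theta+o(1)$ uniformly. Hence $\int_\Sigma(\e_3\cdot\e_r)\nu_3\,dS>0$. Integrating~\eqref{multiplier} against $\nu_3$ now gives $\mu=0$. Thus $\mathscr G$ is constant, and~\eqref{hollow} or~\eqref{filled} holds.

The stated regularity follows from Sobolev embedding. The description of $\Sigma$ holds with $a=\ep\rho$, and $\gamma=2\pi\ep\rho v_0=\pm4\pi\rho/(\lambda L)$. Their asymptotics follow from~\eqref{scaling}. To locate the ring, we write $\mathscr F=0$ as
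\[
b^4\mathfrak f(b)+b^4\mathscr F_0/m^2=o(1).
\]
The function $b^4\mathfrak f(b)$ extends continuously to $[0,1/2]$, takes the value $-3/(64\pi)$ at $0$, and vanishes only at $b_*$. In the filled case, this forces $b\to b_*$. In the hollow case, \eqref{buoyancy} shows first that $b\lesssim\beta\to0$, and then that $b/\beta\to1$. The formulas for $\eta$ follow from~\eqref{eta asymptotics} and the continuity of $b\mapsto\Upsilon_b$ in $H^{n+2}$.
\end{proof}

\section{Nonexistence in deep water}\label{deep section}

We again use the balance of vertical momentum, this time without any expansion. In the absence of hollow cores, the following identity is a relative of the vanishing of the excess mass proved in~\cite{CWW}. It needs no pointwise decay.

\begin{lemma}[Vertical momentum]\label{momentum lemma}
Every deep-water wave with submerged vorticity satisfies
\[
\int_{\R^2}\Big(\tfrac12|\bv|^2+c\,v_3\,\partial_1\eta\Big)\Big|_{\fS}\,dx'=-g|\fV|.
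\]
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $K$, and test the vertical momentum equation against it. On the boundary of each hollow core, $\bu$ is tangent and $p$ is a constant minus $\sigma_{\mathrm v}H$. The boundary terms therefore vanish, and
\[
\int_{\Omega\setminus\fV}\big(u_3\,\bu\cdot\nabla\chi+p\,\partial_3\chi-g\chi\big)\,dx=0.
\]
On the connected set $\Omega\setminus K$, the quantity $p+\frac12|\bu|^2+gx_3$ is constant. Substituting this and $\bu=\bv-c\e_1$ gives
\[
\int\mathbf J\cdot\nabla\chi\,dx+c\int(\nabla\chi\times\bv)\cdot\e_2\,dx=-g|\fV|,\qquad\mathbf J=v_3\bv-\tfrac12|\bv|^2\e_3.
\]
The field $\nabla\chi\times\bv$ is divergence free and compactly supported, and $\e_2=\nabla x_2$. So the second integral is zero. This is the step that fails in two dimensions, where the corresponding integral is, up to sign, the total circulation.

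Outside $K$, the field $\mathbf J$ is divergence free and integrable, and its trace on $\fS$ is integrable. Applying the divergence theorem to $(1-\chi)\mathbf J$, with a cutoff at infinity, gives
\[
\int_{\R^2}\mathbf J|_{\fS}\cdot(-\nabla\eta,1)\,dx'=g|\fV|.
\]
The lemma follows from the kinematic condition $\bv\cdot(-\nabla\eta,1)=-c\,\partial_1\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deep theorem}]
All norms below are in $L^2(\R^2)$, with $\bv$ evaluated on $\fS$. Completing the square in Lemma~\ref{momentum lemma} gives $\|\bv+c\,\partial_1\eta\,\e_3\|\leq|c|\,\|\partial_1\eta\|$. Hence
\begin{equation}\label{trace bounds}
\|v_1\|\leq|c|\,\|\nabla\eta\|,\qquad\|\bv\|\leq2|c|\,\|\nabla\eta\|.
\end{equation}
Let $H=-\dv\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)$. The dynamic condition on $\fS$ is
\[
g\eta+\sigma_{\mathrm s}H=cv_1-\tfrac12|\bv|^2,
\]
with no additive constant because every term is in $L^2$. By~\eqref{trace bounds},
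\[
\|g\eta+\sigma_{\mathrm s}H\|\leq|c|\Big(|c|+\sup_{\fS}|\bv|\Big)\|\nabla\eta\|.
\]
On the other hand,
\[
\|g\eta+\sigma_{\mathrm s}H\|^2\geq4g\sigma_{\mathrm s}\int_{\R^2}\eta H\,dx'
=4g\sigma_{\mathrm s}\int_{\R^2}\frac{|\nabla\eta|^2}{\sqrt{1+|\nabla\eta|^2}}\,dx'.
\]
Under~\eqref{deep condition}, these two inequalities force $\nabla\eta=0$, and so $\eta=0$. Then $\bv=0$ on $\fS$ by~\eqref{trace bounds}, and $|\fV|=0$ by Lemma~\ref{momentum lemma}. Extended by zero above $\fS$, the field $\bv$ is weakly divergence free and curl free in the connected set $\R^3\setminus K$. It is therefore real analytic there, and so it vanishes identically.
\end{proof}

\end{document}
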